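\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\ov}{\overline}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Generic competing systems in every dimension]{Generic configurations of strongly competing systems in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a fixed number of segregated species in a bounded Lipschitz domain of $\R^n$. We prove that generically the singular set of the free boundary consists of triple junctions, outside a closed set of dimension at most $n-3$ which is empty when $n=2$. The bound is optimal for four or more species. The conclusion holds in the sense of Baire category, and also for almost every perturbation of one species on an arbitrarily small portion of the boundary. The proof relies on two-valued Jacobi fields and on a refinement of the stratification of the singular set.
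\end{abstract}

\maketitle

\section{Introduction}

Fix integers $n,N\geq2$, a bounded connected Lipschitz open set $\Omega\subset\R^n$, and the tree
\[
\Sigma_N:=\{se_i: s\geq0,\ 1\leq i\leq N\}\subset\R^N .
\]
Let $\cU_N(\Omega)$ be the set of maps $U=(u_1,\dots,u_N)\in H^1(\Omega;\Sigma_N)$ which minimize $\int_\Omega|\nabla U|^2$ for their own trace. Some components are allowed to vanish identically. With the $H^1$ distance, $\cU_N(\Omega)$ is a complete metric space.

For $U\not\equiv0$, the \emph{multiplicity} $m_U(x)$ is the number of indices $i$ with $x\in\ov{\{u_i>0\}}$, and the \emph{frequency} is
\[
\lambda_U(x):=\lim_{r\to0}\frac{r\int_{B_r(x)}|\nabla U|^2}{\int_{\pa B_r(x)}|U|^2}.
\]
The zeros of frequency $1$ form smooth interfaces between two species. All the other zeros belong to the singular set $S(U):=\{\lambda_U\geq3/2\}$, which has dimension at most $n-2$. By a theorem of Ognibene and Velichkov \cite{ov}, the points of frequency $3/2$ form an $(n-2)$-manifold of triple junctions, along which three interfaces meet at equal angles. Our object is the remaining closed set
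\[
R(U):=\{x\in\Omega:\lambda_U(x)>3/2\}.
\]
It can have dimension $n-2$, as $|U|=|x_1x_2|$ shows.

Lanzara, Montefusco, Nesi and Spadaro \cite{lmns} proved that only triple junctions occur generically, in the sense of Baire, when $n=2$, $\Omega$ is simply connected, and the number of species is left free. Our main result keeps $N$ fixed and removes the restrictions on the topology and on the dimension.

\begin{theorem}\label{t:main}
The maps $U\not\equiv0$ such that
\begin{equation}\label{e:main}
R(U)=\emptyset\quad\text{if } n=2,\qquad \dim_{\cH}R(U)\leq n-3\quad\text{if } n\geq3
\end{equation}
form a residual subset of $\cU_N(\Omega)$. If $n\geq3$ and $N\geq4$, then $\cH^{n-3}(R(U))>0$ for all $U$ in a nonempty open subset of $\cU_N(\Omega)$.
\end{theorem}

The theorem follows from a statement on small perturbations of a given datum. Let $g$ be the trace of a map in $H^1(\Omega;\Sigma_N)$. We call $g$ \emph{admissible} if
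\[
g_1\geq c_0>0\quad\text{a.e. on }\pa\Omega\cap B_{2\rho_*}(x_*)
\]
for some $x_*\in\pa\Omega$ and $\rho_*>0$. Up to relabelling, this includes every nonzero continuous datum. Put $B_*:=B_{\rho_*}(x_*)$. Choose $\psi_j\in C_c^\infty(B_*)$ whose span is $C^1$-dense in $C_c^\infty(B_*)$, with $\sum_j\|\psi_j\|_{C^1}\leq c_0/2$. Give $Q:=[-1,1]^{\mathbb N}$ the product topology and the product of the uniform probability measures. For $t\in Q$ we set
\[
\Psi(t):=\sum_jt_j\psi_j,\qquad U^t:=\text{the minimizer with trace } g+\Psi(t)e_1 .
\]
Only the first species is modified, and the portion of $\pa\Omega$ occupied by each species does not change.

We say that a subset of $Q$ has \emph{codimension at least $c$} if it is covered by countably many compact sets $A\subset Q$ with the following property: for every large $l$ and every $(t_{l+1},t_{l+2},\dots)$, the slice $\{(t_1,\dots,t_l):t\in A\}$ has finite $\cH^{l-c}$ measure. If $c\geq1$, each $A$ is null by Fubini's theorem, hence nowhere dense. So the set is both null and meagre.

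A blow-up of $U$ is a \emph{cylinder} if it depends on at most two variables in suitable orthonormal coordinates. The \emph{index} of a blow-up is the number of its homogeneous Jacobi fields of lower degree (see Proposition \ref{p:exp}).

\begin{theorem}\label{t:ae}
Let $g$ be admissible. For all $t$ outside a set of codimension at least one:
\begin{itemize}
\item[i.] $U^t$ satisfies \eqref{e:main};
\item[ii.] there is no point of $R(U^t)$ at which all blow-ups are cylinders;
\item[iii.] at every zero $x$ where the blow-up of $U^t$ is unique up to rotations, it has index at most $n$, and $m_{U^t}(x)\leq n+1$.
\end{itemize}
Moreover, if $n=2$ and $k_1,\dots,k_p\geq4$, the set of $t$ for which $U^t$ has $p$ distinct points where $k_1,\dots,k_p$ nodal arcs meet has codimension at least $\sum_i(k_i-3)$.
\end{theorem}

The passage from ii.\ to i.\ requires the following result, which involves no perturbation.

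\begin{theorem}\label{t:cyl}
Let $n\geq3$ and $0\not\equiv U\in\cU_N(\Omega)$. The set of zeros of $U$ at which at least one blow-up is not a cylinder has Hausdorff dimension at most $n-3$.
\end{theorem}

We do not prove that $R(U)$ is generically locally finite when $n=3$. Nor do we remove the uniqueness assumption from iii.\ when $n\geq3$.

\subsection{Competing species and earlier results}
The maps in $\cU_N(\Omega)$ are the limits, as $\beta\to+\infty$, of the nonnegative solutions of $\Delta u_i=\beta u_i\sum_{j\neq i}u_j$ with segregated boundary data \cite{ctv2,wz}. Their regularity theory goes back to \cite{gs,sun,ctv1,cl,tt}; see the survey \cite{ovs}. The singular set is rectifiable \cite{alper,dees}. Its local structure is known near triple junctions \cite{ov,dss1} and, by recent work of De Silva, Savin and Shahgholian \cite{dss2}, near tetrahedral junctions.

For four species in the plane, Lanzara and Montefusco \cite{lm} showed that a quadruple point imposes a condition on the datum. The authors of \cite{lmns} suggest that such configurations have finite codimension, and the last assertion of Theorem \ref{t:ae} gives a lower bound of this kind for every planar configuration. The method of \cite{lmns} is based on the Hopf differential. We know of no earlier genericity result for this problem in dimension $n\geq3$.

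As for Theorem \ref{t:cyl}, the classical stratification gives \emph{one} cylindrical blow-up outside a set of dimension $n-3$. For the related multivalued Dirichlet minimizers, Krummel and Wickramasekera \cite{kw} obtain a unique cylindrical blow-up outside an $\cH^{n-2}$-null set.

\subsection{Geometry of the perturbations}
Away from $S(U)$, the function $|U|$ is the modulus of a two-valued harmonic function, and the linearized problem is the Laplace equation with the same monodromy. Heuristically, a singularity persists only if all the linearized modes of degree lower than its frequency vanish. A cylinder with at least four sectors has more than $n$ such modes, while the position of the singular point supplies only $n$ parameters.

This count is the one behind the generic regularity theorems of Y.~Li and Z.~Wang \cite{lw} for minimal hypersurfaces, and of X.~Li \cite{li} for harmonic maps into analytic manifolds. Those results concern isolated singularities with unique tangent cones. Here the singularities are not isolated, uniqueness of blow-ups is unknown, and the monodromy changes with the solution. We therefore compare pairs of solutions directly, through a three-annulus argument of the type introduced by Simon \cite{simon}.

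We also borrow the duality proof of Runge's theorem \cite{lax}, the counting of good and bad scales of Cheeger and Naber \cite{cn}, and the idea of estimating singular sets jointly in space and parameter \cite{frs}. The linearized problem at the triple and tetrahedral cones appears in \cite{ov,dss2}, and two-valued eigenfunctions on the sphere are studied in \cite{tw}.

\subsection{Structure of the paper}
Section \ref{s:2} recalls the known theory and states four propositions on Jacobi fields, which are proved in Section \ref{s:3}. Section \ref{s:4} contains the proof of Theorem \ref{t:cyl}. In Section \ref{s:5} we estimate the set of parameters producing prescribed singularities. Theorems \ref{t:ae} and \ref{t:main} are proved in Section \ref{s:6}.

\section{Jacobi fields and segregated states}\label{s:2}

\subsection{Known facts}
Put $\hat u_i:=u_i-\sum_{j\neq i}u_j$. A \emph{solution} in a connected open set $D\subset\R^n$ is a map $U\in H^1_{\rm loc}(D;\Sigma_N)$ with
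\[
\Delta u_i\geq0,\qquad \Delta\hat u_i\leq0\qquad\text{for all } i.
\]
Solutions are exactly the local minimizers of the energy \cite{ctv1,wz}. We write
\[
\|f\|_{x,r}^2:=\frac1{|B_r|}\int_{B_r(x)}|f|^2,\qquad \|f\|_r:=\|f\|_{0,r}.
\]
A \emph{cone} is a nonzero solution in $\R^n$ which is homogeneous of positive degree. Let $\cM_\lambda$ be the set of cones of degree $\lambda$ with $\|C\|_1=1$. We use the following facts; see \cite[Section 2]{ov} and \cite{ovs} for a summary.

\begin{itemize}
\item[(F1)] Solutions are locally Lipschitz, with local bounds depending only on the $L^2$ norm. A sequence bounded in $L^2_{\rm loc}$ has a subsequence converging to a solution, locally uniformly and in $H^1_{\rm loc}$. In particular $\cM_\lambda$ is compact \cite{gs,tt}.

\item[(F2)] If $U\not\equiv0$, the quotient defining $\lambda_U(x)$ is nondecreasing in $r$, and $\lambda_U(x)$ is upper semicontinuous in $(U,x)$. If the quotient is at most $\Lambda$ at radius $r$, then
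\[
(s/r)^{\Lambda}\|U\|_{x,r}\leq\|U\|_{x,s}\leq(s/r)^{\lambda_U(x)}\|U\|_{x,r}\qquad(s<r).
\]
The \emph{blow-ups} at a zero $x$ are the subsequential limits of $U(x+r\,\cdot)/\|U\|_{x,r}$ as $r\to0$, and they belong to $\cM_{\lambda_U(x)}$. For $C\in\cM_\lambda$, the set $\{\lambda_C\geq\lambda\}$ is the \emph{spine} of $C$, that is, the subspace along which $C$ is translation invariant \cite{gs,tt}.

\item[(F3)] Every zero has frequency $1$ or at least $3/2$ \cite{st}. Near a zero of frequency $1$ only two components $u_a,u_b$ are nonzero, and $u_a-u_b$ is harmonic with nonvanishing gradient. The closed set $S(U)$ is countably $(n-2)$-rectifiable \cite{alper,dees}, and discrete if $n=2$. Hence $\{U=0\}$ is Lebesgue null, while $S(U)$ has zero $H^1$-capacity and disconnects no open set.

\item[(F4)] In suitable coordinates $(z,y)\in\mathbb C\times\R^{n-2}$, a cylinder satisfies $|C|=c\,|\Re z^{k/2}|$ for an integer $k\geq2$, with different components on adjacent sectors. We denote by $\cC_k\subset\cM_{k/2}$ the compact set of these cylinders. If $n\geq3$, the zeros at which no blow-up is a cylinder form a set of dimension at most $n-3$ (Almgren's stratification, see \cite{white}).

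\item[(F5)] One has $\cM_{3/2}=\cC_3$, and $R(U)=\{\lambda_U\geq3/2+\delta_n\}$ for some $\delta_n>0$ \cite{ov}.
\end{itemize}

The tree distance between two solutions is $d(U,V)=\sum_i|u_i-v_i|$. It is subharmonic (cf.\ \cite[Lemma 2.7]{dss1}). Indeed, near a point where it is positive we have $u_i>v_i$ for some $i$, after possibly exchanging $U$ and $V$. There $d(U,V)=u_i-\hat v_i$, and $u_i$ is harmonic. Consequently a solution in $H^1(\Omega)$ is determined by its trace, and $\cU_N(\Omega)$ is the set of all such solutions.

The next lemma is a form of the clean-up principle of \cite{gs,sun,cl}. We include a proof.

\begin{lemma}\label{l:clean}
Let $U_j\to U\not\equiv0$ be solutions converging locally uniformly in $D$, and assume $u_i\equiv0$ in $D$. Then on every compact subset of $D$ we have $u_{j,i}\equiv0$ for large $j$.
\end{lemma}

\begin{proof}
Suppose that $u_{j,i}(x_j)>0$, with $x_j$ in a compact set. Fix a small $r_0$ and put $a_j(r):=\|u_{j,i}\|_{x_j,r}/\|U_j\|_{x_j,r}$. Then $a_j(r_0)\to0$, whereas $a_j(r)\to1$ as $r\to0$ for each $j$. Let $r_j$ be the largest radius among $r_0,r_0/2,r_0/4,\dots$ such that $a_j(r_j/2)>a_j(r_j)$. Then $0<a_j(r_j)\leq a_j(r_0)$.

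Set $W_j:=U_j(x_j+r_j\cdot)/\|U_j\|_{x_j,r_j}$. By (F1) and (F2), $\|W_j\|_{1/2}\geq c>0$, and a subsequence converges in $B_1$ to a solution $W\not\equiv0$ with $w_i\equiv0$. The subharmonic functions $w_{j,i}/\|w_{j,i}\|_1$ are locally bounded. On each compact subset of $\{W\neq0\}$ they vanish for large $j$. Since $\{W=0\}$ is null, they tend to zero in $L^2(B_{1/2})$. Thus $a_j(r_j/2)/a_j(r_j)\to0$, a contradiction.
\end{proof}

In particular, $m_U(x)$ is the number of nonzero components of any blow-up at $x$. By (F5), $m_U\leq3$ outside $R(U)$.

\subsection{Jacobi fields}
Let $U\not\equiv0$ be a solution in $D$. A \emph{chart} is a ball $B\subset D\setminus S(U)$ together with a harmonic function $h$ on $B$ such that $|h|=|U|$. Charts cover $D\setminus S(U)$, and $h$ is determined up to sign.

A \emph{section} is a function $v$ on $\{U\neq0\}$, hence defined a.e.\ in $D$. We call it smooth, Lipschitz or harmonic if, in every chart, $v\sgn h$ extends to a function on $B$ with that property. The quantities $|v|$, $vw$ and $\nabla v\cdot\nabla w$ are computed in charts and do not depend on the sign of $h$. A \emph{Jacobi field} is a harmonic section which is bounded on compact subsets of $D$.

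\begin{proposition}\label{p:lin}
Let $U_j,V_j$ be solutions converging locally uniformly in $D$ to the same $U\not\equiv0$. Let $\eps_j>0$ be such that $d(U_j,V_j)/\eps_j$ is bounded in $L^2_{\rm loc}(D)$. Then there is a Jacobi field $v$ of $U$ such that, along a subsequence,
\[
\frac{|V_j|-|U_j|}{\eps_j}\to v\ \text{ locally uniformly in }\{U\neq0\},\qquad
\frac{d(U_j,V_j)}{\eps_j}\to|v|\ \text{ in }L^2_{\rm loc}(D).
\]
\end{proposition}

\begin{proposition}\label{p:exp}
Let $C\in\cM_\lambda$. There are \emph{exponents} $0\leq\mu_1\leq\mu_2\leq\dots\to\infty$ and Jacobi fields $\varphi_i$ of $C$, homogeneous of degree $\mu_i$ and orthonormal on $\pa B_1$, with the following property. Every Jacobi field $v$ of $C$ in $B_1$ equals $\sum_i a_i\varphi_i$ in $L^2(\pa B_r)$ for all $r<1$, with constant coefficients $a_i$. Set $\ind C:=\#\{i:\mu_i<\lambda\}$. Then:
\begin{itemize}
\item[i.] $\ind C\geq m_C(0)-1$;
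\item[ii.] if $C\in\cC_k$ with $k\geq3$, the exponents depend only on $n$ and $k$ and lie in $\frac k2+\Z$. Moreover $\ind C=k-1$ if $n=2$, and $\ind C\geq n+1$ if $k\geq4$.
\end{itemize}
\end{proposition}

\subsection{Slow decay}
For a compact set $\cK\subset\cM_\lambda$ we define
\[
e_\cK(U,x,r):=\inf_{a\geq0,\ C\in\cK}\frac{\|d(U(x+\cdot),aC)\|_r}{\|U\|_{x,r}},
\]
and we omit $x$ when $x=0$. A function $f$ is \emph{$\gamma$-slow at scale $r$} if
\[
0<\|f\|_r\leq2^\gamma\|f\|_{r/2}.
\]
In the next two statements $\cK\subset\cM_\lambda$ is compact, $\gamma\in(0,\lambda)$, and the solutions are nonzero.

\begin{proposition}\label{p:slow}
Assume that $\gamma$ is not an exponent of any cone in $\cK$. There is $\eta>0$ with the following property. Let $U,V$ be solutions in $B_r$ with $e_\cK(U,r)\leq\eta$ and $e_{\cM_\lambda}(V,r)\leq\eta$. If $f:=d(U,V)$ is $\gamma$-slow at scale $r$, then $f$ is $\gamma$-slow at scale $r/2$, and $\|f\|_r\leq\|U\|_r$.
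\end{proposition}

\begin{proposition}\label{p:local}
Assume that every cone in $\cK$ has at least $J$ exponents smaller than $\gamma$. There is $\eta>0$ with the following property. If $U$ is a solution in $B_{3r}$ and $e_\cK(U,3r)\leq\eta$, then $U$ has a $J$-dimensional space of Jacobi fields in $B_{2r}$ whose nonzero elements satisfy $\|v\|_r<2^\gamma\|v\|_{r/2}$.
\end{proposition}

\section{Proofs of Propositions \ref{p:lin}--\ref{p:local}}\label{s:3}

\subsection{The Dirichlet problem for sections}\label{ss:dir}
Let $D$ be bounded. Denote by $H_0(D)$ the completion, in the norm $\|\nabla w\|_{L^2}$, of the smooth sections with compact support in $D\setminus S(U)$. If $w\in H_0(D)$ then $|w|\in H^1_0(D)$, so Poincar\'e's inequality holds.

\smallskip
(a) \emph{If $v$ is a Jacobi field, then $|v|$ extends to a subharmonic function in $D$, and $\zeta v\in H_0(D)$ for every $\zeta\in C_c^\infty(D)$.}

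The first claim holds because $|v|$ is subharmonic off the polar set $S(U)$ and locally bounded. For the second, take Lipschitz functions $\chi_j$ with values in $[0,1]$, vanishing near $S(U)\cap\operatorname{supp}\zeta$, with $\chi_j\to1$ in $H^1$. If $\phi$ is Lipschitz with compact support in $D\setminus S(U)$, then $\int|\nabla(\phi v)|^2=\int v^2|\nabla\phi|^2$. Taking $\phi=\zeta(\chi_j-\chi_l)$ shows that $\zeta\chi_jv$ is a Cauchy sequence in $H_0(D)$.

\smallskip
(b) \emph{If $\phi$ is a bounded smooth section of finite energy, the minimizer $v$ of the energy in $\phi+H_0(D)$ is a Jacobi field, and $|v|\leq\sup|\phi|$.}

Indeed $v$ is harmonic in every chart. Symmetric truncation at height $\sup|\phi|$ is compatible with changes of sign, preserves $\phi+H_0(D)$, and does not increase the energy. The bound follows from uniqueness of the minimizer.

\smallskip
(c) \emph{Let $U_j\to U$ locally uniformly. Every point of $D\setminus S(U)$ lies in a chart $(B,h)$ with $h=u_a-u_b$ such that, for large $j$, the function $h_j:=u_{j,a}-u_{j,b}$ makes $B$ a chart of $U_j$.}

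By (F3) and Lemma \ref{l:clean}, the other components of $U_j$ vanish near the point. So $h_j$ is harmonic and converges smoothly to $h$. In particular $\nabla h_j\neq0$ on $B\cap\{h_j=0\}$.

\subsection{Proof of Proposition \ref{p:lin}}
The functions $d(U_j,V_j)/\eps_j$ are subharmonic, hence locally uniformly bounded. In a chart as in (c), let $h_j$ and $h_j'$ correspond to $U_j$ and $V_j$. Then $d(U_j,V_j)=|h_j'-h_j|$, so the harmonic functions $(h'_j-h_j)/\eps_j$ converge along a subsequence. On compact subsets of $\{h\neq0\}$ we have $|V_j|-|U_j|=(h'_j-h_j)\sgn h$ for large $j$. A diagonal argument produces $v$, and dominated convergence gives the convergence in $L^2_{\rm loc}$. \qed

\subsection{Proof of Proposition \ref{p:exp}}
Since $S(C)$ is a cone of zero capacity, $S':=S(C)\cap\pa B_1$ has zero capacity in the sphere. Let $H$ be the $H^1$-completion of the smooth sections with compact support in $\pa B_1\setminus S'$. By a cut-off argument, $H$ contains every bounded section of finite energy.

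If $w_j$ is bounded in $H$, then $|w_j|$ is bounded in $H^1(\pa B_1)$, hence in $L^q$ for some $q>2$. Together with Rellich's theorem away from $S'$, this shows that $H$ embeds compactly in $L^2$. So there is an orthonormal basis of eigensections, with eigenvalues $\mu_i(\mu_i+n-2)$, $\mu_i\geq0$.

Let $\varphi_i$ be their $\mu_i$-homogeneous extensions, which are harmonic sections. The function $|\varphi_i|$ belongs to $H^1_{\rm loc}(\R^n\setminus\{0\})$ and is subharmonic off a set of zero capacity. It is therefore subharmonic in $\R^n\setminus\{0\}$ and bounded on $\pa B_1$. Thus $\varphi_i$ is a Jacobi field.

If $v$ is a Jacobi field in $B_1$, then by (a) it has locally finite energy, and $v(r\,\cdot)\in H$ for a.e.\ $r$. Hence $b(r):=\int_{\pa B_1}v(r\,\cdot)\varphi_i$ solves
\[
r^2b''+(n-1)rb'=\mu_i(\mu_i+n-2)b .
\]
Since $b$ is bounded near $0$, we get $b=a_ir^{\mu_i}$. This proves the expansion.

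\smallskip
i. We use Courant's argument. Let $C_1,\dots,C_m$ be the nonzero components of $C$. On the sphere they are bounded Lipschitz sections with disjoint positivity sets. Each of them has Rayleigh quotient $\lambda(\lambda+n-2)$, and so does every nonzero linear combination. If $\ind C\leq m-2$, some nonzero combination of $C_1,\dots,C_{m-1}$ is orthogonal to all $\varphi_i$ with $\mu_i<\lambda$. It is then an eigensection, and it vanishes on $\{C_m>0\}$. This is impossible, because eigensections are analytic on the connected set $\pa B_1\setminus S'$.

\smallskip
ii. Write $z=\varrho e^{i\theta}$. Multiplication by $\sgn\Re z^{k/2}$ identifies Jacobi fields with the locally bounded harmonic functions $w(\varrho,\theta,y)$ on $\{\varrho>0\}$ such that $w(\varrho,\theta+2\pi,y)=(-1)^kw(\varrho,\theta,y)$. So the exponents depend only on $n$ and $k$.

Let $w$ be homogeneous of degree $\mu$, and let $\varrho^{|\nu|}f(\varrho,y)e^{i\nu\theta}$, with $\nu\in\frac k2+\Z$, be a nonzero Fourier mode of $w$. Then
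\[
f_{\varrho\varrho}+\frac{2|\nu|+1}{\varrho}f_\varrho+\Delta_yf=0 .
\]
Thus $f(|X|,y)$ is harmonic in $(\R^{2|\nu|+2}\setminus\{0\})\times\R^{n-2}$. It is locally $O(|X|^{-|\nu|})$, so the singularity on $\{X=0\}$ is removable. Being homogeneous, it is a polynomial, and $\mu-|\nu|$ is a nonnegative integer.

If $n=2$, then $f$ is constant. The homogeneous fields are spanned by the real and imaginary parts of $z^\nu$, with $0\leq\nu\in\frac k2+\Z$, and $k-1$ of these have degree less than $k/2$. For general $n$ and even $k\geq4$, the functions $1,x_1,\dots,x_n$ give $n+1$ fields of degree less than $k/2$. For odd $k\geq5$, the real and imaginary parts of $z^{1/2}$, $z^{3/2}$ and $y_lz^{1/2}$ give $2n\geq n+1$ such fields. \qed

\subsection{Proof of Proposition \ref{p:slow}}
Take $r=1$, and suppose that $U_j,V_j$ are counterexamples with $\eta\to0$. Multiply both maps by the same constant so that $\max(\|U_j\|_1,\|V_j\|_1)=1$. Along a subsequence, $U_j\to aC$ and $V_j\to a'C'$ in $L^2(B_1)$, with $C\in\cK$, $C'\in\cM_\lambda$ and $\max(a,a')=1$.

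If $aC\neq a'C'$, then $f_j:=d(U_j,V_j)$ converges to a nonzero $\lambda$-homogeneous function. Since $\gamma<\lambda$, this contradicts slowness at scale $1$. Hence both limits equal $C$, and $\|f_j\|_1\leq\|U_j\|_1$ for large $j$. It must therefore be slowness at scale $1/2$ that fails.

Apply Proposition \ref{p:lin} with $\eps_j:=\|f_j\|_{1/2}$. We obtain a Jacobi field $v$ of $C$ in $B_1$ with
\[
\|v\|_1\leq2^\gamma,\qquad\|v\|_{1/2}=1,\qquad\|v\|_{1/4}\leq2^{-\gamma}.
\]
By Proposition \ref{p:exp}, $\|v\|_s^2=\sum_ib_i(2s)^{2\mu_i}$ with $b_i\geq0$ and $\sum_i b_i=1$. The three relations give
\[
\sum_ib_i\big(4^{\mu_i-\gamma}+4^{\gamma-\mu_i}-2\big)\leq0 .
\]
This is impossible, because $\mu_i\neq\gamma$ for all $i$. \qed

\subsection{Proof of Proposition \ref{p:local}}
Take $r=1$, and suppose that $U_j$ are counterexamples with $\eta\to0$. After normalization, $U_j\to C\in\cK$ locally uniformly in $B_3$. Every nonzero element of the span of $\varphi_1,\dots,\varphi_J$ satisfies the required strict inequality. This property of a $J$-tuple is open in $L^2(B_1)^J$. So it suffices to approximate a given $\varphi=\varphi_i$ in $L^2(B_1)$, within any prescribed error and along a subsequence, by Jacobi fields of $U_j$ in $B_2$.

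Let $\chi$ be smooth, with values in $[0,1]$, and vanishing near $S(C)\cap\ov B_2$. Cover $\ov B_2\cap\operatorname{supp}\chi$ by finitely many charts as in (c). Define a section $\phi_j$ of $U_j$ by requiring that $\phi_j\sgn h_j$ be the smooth extension of $\chi\varphi\sgn h$ in each of them. This is consistent for large $j$, since on overlaps the functions $h_j$ differ by the same signs as the functions $h$. The sections $\phi_j$ have the same modulus and energy as $\chi\varphi$, and $\phi_j\to\chi\varphi$ a.e.

Let $v_j\in\phi_j+H_0(B_2)$ be given by (b). These fields have uniformly bounded modulus and energy, and $|v_j-\phi_j|$ is bounded in $H^1_0(B_2)$. By (c), a subsequence converges a.e.\ and in $L^2$ to a Jacobi field $v$ of $C$ of finite energy, with $|v-\chi\varphi|\in H^1_0(B_2)$.

By (a), $|v-\varphi|$ is subharmonic. Its trace on $\pa B_2$ is at most $(1-\chi)|\varphi|$. The set $S(C)\cap\pa B_2$ is $\cH^{n-1}$-null, so we can choose $\chi$ making this trace arbitrarily small in $L^1(\pa B_2)$. Then $|v-\varphi|$ is arbitrarily small in $B_1$. \qed

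\section{Singular set of a fixed solution}\label{s:4}

In this section $n\geq3$, $k\geq3$ and $\lambda=k/2$. We abbreviate $e:=e_{\cC_k}$ and $\sigma:=e_{\cM_\lambda}$.

At a scale where $U$ is far from the cylinders, the points of frequency $\lambda$ lie near an $(n-3)$-plane. The difficulty comes from the long ranges of scales where $U$ is close to a cylinder. We shall see that the same confinement holds on all but a small fraction of each such range, provided the range is preceded by a non-cylindrical scale.

\subsection{Non-cylindrical scales}
\begin{lemma}\label{l:non}
Let $\gamma\in(\lambda-1,\lambda)$ and $\eta,\theta,\tau\in(0,1)$. There are $\sigma_1\in(0,1/8)$, independent of $\tau$, and $\sigma_2>0$ such that the following holds for every solution $U$ in $B_1$ with $e(U,1)>\eta$.
\begin{itemize}
\item[i.] If $\sigma(U,1)\leq\sigma_1$, there is an $(n-3)$-dimensional subspace $P$ with this property. Whenever $0<|\xi|\leq\sigma_1$ and $\dist(\xi,P)\geq\theta|\xi|$, the function $f:=d(U,U(\xi+\cdot))$ is $\gamma$-slow at scale $1/2$, and
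\[
\|f\|_{1/2}\geq\sigma_1|\xi|\,\|U\|_{1/2}.
\]
\item[ii.] If $\sigma(U,1)\leq\sigma_2$, the points of $\ov B_{1/2}$ with frequency $\lambda$ lie within distance $\tau$ of an $(n-3)$-dimensional subspace.
\end{itemize}
\end{lemma}

\begin{proof}
In both cases take normalized counterexamples $U_j$, with the corresponding constant tending to zero. A subsequence converges in $L^2(B_1)$ to some $C\in\cM_\lambda\setminus\cC_k$. The spine of $C$ has dimension at most $n-3$. Let $P$ be an $(n-3)$-dimensional subspace containing it. By (F2), limits of points of frequency $\lambda$ belong to $P$, which proves ii.

For i., let $\xi_j\to0$ violate the conclusion for $U_j$ and $P$. We may assume $\xi_j/|\xi_j|\to\omega\notin P$. The functions $d(U_j,U_j(\xi_j+\cdot))/|\xi_j|$ are bounded in $B_{1/2}$ by (F1). On $\{C\neq0\}$ they converge to $\big|\pa_\omega|C|\big|$. This limit is nonzero and homogeneous of degree $\lambda-1<\gamma$. So both conclusions hold for large $j$, a contradiction.
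\end{proof}

\subsection{Proof of Theorem \ref{t:cyl}}
By (F4) and (F5), it is enough to fix $k$ and consider the points of frequency $\lambda=k/2$ having a non-cylindrical blow-up. They form the union of the sets
\[
E_\eta:=\{x:\lambda_U(x)=\lambda,\ e(U,x,r)>\eta\text{ for infinitely many dyadic } r\to0\},
\]
which increase as $\eta\downarrow0$.

\medskip
\noindent\textbf{Step 1: choice of the constants.}
Fix $\delta\in(0,1/2)$ and put $\gamma:=\lambda-1+\delta$. This is not an exponent of the cylinders in $\cC_k$. Let $\eta$ be any positive number below the constant of Proposition \ref{p:slow} for $\cC_k$ and $\gamma$. Fix an integer $L\geq1$, and put $M:=2^L$ and $\theta:=1/M$. Take $\sigma_1$ from Lemma \ref{l:non}. Choose an integer $T\geq2$ with
\begin{equation}\label{e:T}
2^{-T}\leq\sigma_1,\qquad\delta T\geq2L+\log_2(8/\sigma_1),
\end{equation}
and take $\sigma_2$ corresponding to $\tau:=\theta2^{-T-1}$.

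At points of frequency $\lambda$ we have $\sigma(U,x,r)\to0$ as $r\to0$. Hence $E_\eta$ is a countable union of sets $F$, each contained in a unit cube, for which there is $r_0>0$ such that $\dist(F,\pa\Omega)>r_0$ and
\[
\sigma(U,x,r)\leq\min(\eta,\sigma_1,\sigma_2)\qquad\text{for all } x\in F,\ r\leq r_0 .
\]
Fix such an $F$. We call a radius $\rho$ \emph{good for $x\in F$} if $F\cap B_\rho(x)$ lies within distance $\theta\rho$ of an $(n-3)$-plane, and \emph{bad} otherwise. Put $\rho_j:=2\sqrt n\,M^{-j}$.

\medskip
\noindent\textbf{Step 2: there are few bad radii.}
Fix $x\in F$. Let $r_1>r_2$ be consecutive elements of the infinite set of dyadic radii $r\leq r_0$ with $e(U,x,r)>\eta$. Write $r_1/r_2=2^\ell$. We claim that
\begin{equation}\label{e:few}
\#\{j:\rho_j\in(r_2/2,r_1/2]\text{ is bad for }x\}\leq2\delta\ell/L .
\end{equation}
By Lemma \ref{l:non}.ii at scale $r_1$, every radius in $[2^{-T-1}r_1,r_1/2]$ is good. This proves the claim if $\ell\leq T$.

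Let $\ell>T$, and let $\rho\in(r_2/2,r_1/2]$ be bad. Then $\rho\leq\sigma_1r_1$. Let $P$ be given by Lemma \ref{l:non}.i at $x$ and at scale $r_1$. There is a point $x+\xi\in F$ with $|\xi|<\rho$ and $\dist(\xi,P)>\theta\rho$. So $f:=d(U(x+\cdot),U(x+\xi+\cdot))$ is $\gamma$-slow at scale $r_1/2$.

At the scales $r=r_1/2,r_1/4,\dots,2r_2$ we have $e(U,x,r)\leq\eta$ and $\sigma(U,x+\xi,r)\leq\eta$. We can therefore apply Proposition \ref{p:slow} successively at all of them. Together with (F2), this yields
\[
\Big(\frac{4r_2}{r_1}\Big)^{\gamma}\sigma_1\frac{|\xi|}{r_1}\|U\|_{x,r_1/2}
\leq\|f\|_{2r_2}\leq\|U\|_{x,2r_2}
\leq\Big(\frac{4r_2}{r_1}\Big)^{\lambda}\|U\|_{x,r_1/2}.
\]
Since $\lambda-\gamma=1-\delta$, we obtain
\[
\rho<M|\xi|\leq4M\sigma_1^{-1}2^{\delta\ell}r_2 .
\]
The number of $\rho_j$ between $r_2/2$ and this bound is at most $\big(\delta\ell+2L+\log_2(8/\sigma_1)\big)/L$. Now \eqref{e:few} follows from \eqref{e:T}.

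Summing \eqref{e:few} over consecutive intervals, we find for each $x\in F$ infinitely many $i$ such that at most $3\delta i$ of the radii $\rho_0,\dots,\rho_{i-1}$ are bad for $x$.

\medskip
\noindent\textbf{Step 3: covering.}
Subdivide the unit cube containing $F$ into $M$-adic cubes, retaining only those which meet $F$. If a cube of side $M^{-j}$ contains a point of $F$ for which $\rho_j$ is good, it has at most $AM^{n-3}$ retained children, where $A=A(n)\geq1$. In any case it has at most $M^n$ children.

Give mass one to the unit cube, and divide the mass of each cube equally among its retained children. By Step 2, each $x\in F$ lies, for infinitely many $i$, in a cube of side $M^{-i}$ with mass at least
\[
(AM^{n-3})^{-i}M^{-9\delta i}=M^{-is},\qquad s:=n-3+9\delta+\frac{\log A}{\log M}.
\]
There are at most $M^{is}$ cubes of that side with so much mass. Summing over $i\geq i_0$ and letting $i_0\to\infty$ gives $\cH^{s'}(F)=0$ for every $s'>s$. Thus $\dim_\cH E_\eta\leq s$. We conclude by letting $L\to\infty$, then $\eta\to0$, and finally $\delta\to0$. \qed

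\section{Removing singular points}\label{s:5}

We now fix an admissible datum and the family $U^t$ of the Introduction. By the maximum principle,
\[
d(U^t,U^{t'})\leq\|\Psi(t)-\Psi(t')\|_\infty ,
\]
so $U^t$ depends continuously on $t$ in the uniform distance.

The subharmonic function $(c_0-\hat u^0_1)^+$ has zero trace on $\pa\Omega\cap B_{2\rho_*}(x_*)$. Since $\Omega$ is Lipschitz, it tends to zero at those boundary points. Hence there is an open set $O\supset\ov B_*\cap\pa\Omega$ such that $u_1^0\geq3c_0/4$ in $O\cap\Omega$, and consequently
\begin{equation}\label{e:pos}
u_1^t\geq c_0/4\quad\text{in } O\cap\Omega,\qquad\text{for all } t\in Q .
\end{equation}
In $O\cap\Omega$, sections are thus ordinary functions. Let $\kappa\in C_c^\infty(O)$ equal $1$ near $\ov B_*\cap\pa\Omega$.

\subsection{Variations of the boundary datum}
Fix $t\in Q$ and put $U:=U^t$. For $\psi\in C_c^\infty(B_*)$, let $v_\psi\in\kappa\psi+H_0(\Omega)$ be the Jacobi field given by \S\ref{ss:dir}(b). It depends linearly on $\psi$ and does not depend on $\kappa$.

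\begin{lemma}\label{l:var}
\textup{i.} Let $t_j',t_j''\to t$ in $Q$, and let $\eps_j>0$ be such that $\Psi(t'_j-t''_j)/\eps_j\to\psi$ in $C^1$. Then $d(U^{t_j'},U^{t_j''})/\eps_j\to|v_\psi|$ in $L^2_{\rm loc}(\Omega)$.

\textup{ii.} Let $G$ be a finite union of balls with disjoint closures contained in $\Omega$. Every Jacobi field of $U$ in a neighborhood of $\ov G$ is an $L^2(G)$-limit of fields $v_\psi$ with $\psi\in\operatorname{span}\{\psi_j\}$.
\end{lemma}

\begin{proof}
i. The function $d(U^{t_j'},U^{t_j''})/\eps_j$ is bounded by the harmonic extension of its trace $|\Psi(t'_j-t''_j)|/\eps_j$. Let $v$ be any subsequential limit of $(|U^{t_j'}|-|U^{t_j''}|)/\eps_j$ given by Proposition \ref{p:lin}. Then $|v|$ is bounded by the harmonic extension of $|\psi|$. So is $|v_\psi|$, being subharmonic. Both therefore tend to zero at the points of $\pa\Omega\setminus\ov B_*$.

By \eqref{e:pos}, the quotients defining $v$ are bounded harmonic functions in $O\cap\Omega$, and their data on $O\cap\pa\Omega$ converge to $\psi$ in $C^1$. By boundary H\"older estimates, $v$ attains the values $\psi$ continuously on $O\cap\pa\Omega$. The same is true of $v_\psi$. Hence the subharmonic function $|v-v_\psi|$ tends to zero at every boundary point, and $v=v_\psi$.

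\smallskip
ii. Choose $\kappa$ with support disjoint from $\ov G$. Let $f\in L^2(G)$ be orthogonal to all the fields $v_\psi$ in the statement. Let $w\in H_0(\Omega)$ solve
\[
\int_\Omega\nabla w\cdot\nabla\phi=\int_Gf\phi\qquad\text{for all }\phi\in H_0(\Omega).
\]
Take $\phi=v_\psi-\kappa\psi$, and recall that $\int\nabla v_\psi\cdot\nabla w=0$. We get $\int_\Omega\nabla w\cdot\nabla(\kappa\psi)=0$. By density this holds for all $\psi\in C_c^\infty(B_*)$.

Therefore the zero extension of $w$ is harmonic in a small ball centered at $x_*$. That ball meets the exterior of $\ov\Omega$, so $w$ vanishes in it. Now $w$ is a harmonic section on the connected set $\Omega\setminus(\ov G\cup S(U))$, so it vanishes on the whole of this set.

Let $v$ be a Jacobi field near $\ov G$, and let $\zeta$ be a cut-off function supported in its domain and equal to $1$ near $\ov G$. By \S\ref{ss:dir}(a),
\[
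\int_Gfv=\int\nabla w\cdot\nabla(\zeta v)=\int\nabla(\zeta w)\cdot\nabla v=0 .
\]
The last equality follows by approximating $w$ with smooth sections supported away from $S(U)$. Thus $v$ is orthogonal to every such $f$, which proves the claim.
\end{proof}

\subsection{The main lemma}
We call a compact set $\cK\subset\cM_\lambda$ a \emph{model} if all its cones have the same exponents, and we write $\ind\cK$ for their common index. The sets $\cC_k$ are models, and so is the orbit of any cone under $O(n)$.

For each model we fix $0<\gamma<\gamma'<\lambda$, with $\gamma$ larger than all the exponents below $\lambda$. We then fix $\eta(\cK)>0$ so small that Propositions \ref{p:slow} and \ref{p:local} hold, the latter with $J=\ind\cK$, and that
\begin{equation}\label{e:decay}
e_\cK(U,r)\leq\eta(\cK)\quad\Longrightarrow\quad\|U\|_{r/2}\leq2^{-\gamma'}\|U\|_r .
\end{equation}

\begin{lemma}\label{l:main}
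Let $\cK_1,\dots,\cK_p$ be models. Consider the set of $t\in Q$ for which there are distinct points $x_1,\dots,x_p\in\Omega$ with
\[
\limsup_{r\to0}e_{\cK_i}(U^t,x_i,r)<\eta(\cK_i),\qquad i=1,\dots,p.
\]
This set has codimension at least $\sum_i(\ind\cK_i-n)$.
\end{lemma}

\begin{proof}
Put $J:=\sum_i\ind\cK_i$, and let $\gamma_i<\gamma_i'$ be the numbers attached to $\cK_i$. For $r_0>0$, let $K$ be the set of $(x,t)\in\Omega^p\times Q$ such that $\dist(x_i,\pa\Omega)\geq4r_0$, $|x_i-x_{i'}|\geq8r_0$ for $i\neq i'$, and
\[
e_{\cK_i}(U^t,x_i,r)\leq\eta(\cK_i)\qquad\text{for all } r\in(0,3r_0],\ i=1,\dots,p .
\]
The set $K$ is compact. The set in the statement is covered by the projections on $Q$ of countably many such $K$. Fix one of them, and fix $(x,t)\in K$.

\medskip
\noindent\textbf{Step 1: choice of the directions.}
Apply Proposition \ref{p:local} to $U^t$ around each $x_i$, and take the direct sum of the resulting spaces. We get a $J$-dimensional space of Jacobi fields on $\bigcup_iB_{2r_0}(x_i)$, each nonzero element of which satisfies
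\begin{equation}\label{e:strict}
\|v\|_{x_i,r_0}<2^{\gamma_i}\|v\|_{x_i,r_0/2}\qquad\text{for at least one } i .
\end{equation}
This property is stable under small perturbations of a basis in $L^2(\bigcup_iB_{r_0}(x_i))$. By Lemma \ref{l:var}.ii, there are $l_0$ and a $J$-dimensional subspace $Z\subset\R^{l_0}$ such that $v_{\Psi(s)}$ satisfies \eqref{e:strict} for all $s\in Z\setminus\{0\}$.

We regard $\R^{l_0}$ as a subspace of $\ell^\infty$. For $\tau\in\ell^\infty$, let $\Pi\tau$ be the orthogonal projection of $(\tau_1,\dots,\tau_{l_0})$ onto $Z$.

\medskip
\noindent\textbf{Step 2: a Lipschitz estimate.}
We claim that there are a neighborhood $\mathcal O$ of $(x,t)$ and a constant $\Lambda$ such that
\begin{equation}\label{e:lip}
|\Pi(t'-t'')|\leq\Lambda\big(|x'-x''|+\|(\mathrm{Id}-\Pi)(t'-t'')\|_\infty\big)
\end{equation}
for all $(x',t'),(x'',t'')\in K\cap\mathcal O$.

If not, there are sequences $(x_j',t_j')$ and $(x_j'',t_j'')$ in $K$, both converging to $(x,t)$, such that $\eps_j:=|\Pi(t'_j-t''_j)|>0$ and
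\[
|x_j'-x_j''|=o(\eps_j),\qquad (t'_j-t''_j)/\eps_j\to s\ \text{ in }\ell^\infty,\qquad s\in Z,\quad|s|=1.
\]
Choose $i$ for which $v_{\Psi(s)}$ satisfies \eqref{e:strict}, and set
\[
U_j:=U^{t_j'}(x'_{j,i}+\cdot),\qquad V_j:=U^{t_j''}(x''_{j,i}+\cdot),\qquad f_j:=d(U_j,V_j).
\]
By (F1), replacing $x''_{j,i}$ with $x'_{j,i}$ changes $f_j$ by $o(\eps_j)$, uniformly in $B_{r_0}$. Lemma \ref{l:var}.i then gives
\[
f_j/\eps_j\to|v_{\Psi(s)}(x_i+\cdot)|\qquad\text{in } L^2(B_{r_0}).
\]
So we may fix $j$ such that $f_j$ is $\gamma_i$-slow at scale $r_0$.

By the definition of $K$, Proposition \ref{p:slow} applies to $U_j,V_j$ successively at all the scales $2^{-a}r_0$, $a\in\mathbb N$. Using also \eqref{e:decay}, we find
\[
0<2^{-a\gamma_i}\|f_j\|_{r_0}\leq\|f_j\|_{2^{-a}r_0}\leq\|U_j\|_{2^{-a}r_0}\leq2^{-a\gamma_i'}\|U_j\|_{r_0}.
\]
This is absurd for large $a$, and \eqref{e:lip} is proved.

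\medskip
\noindent\textbf{Step 3: dimension of the slices.}
Let $l\geq l_0$, and fix all the coordinates of the parameter after the $l$-th. On the corresponding slice of $K\cap\mathcal O$, estimate \eqref{e:lip} shows that $(t_1,\dots,t_l)$ is a Lipschitz function of the $p$ points and of the component of $(t_1,\dots,t_l)$ orthogonal to $Z$. These variables range in a bounded subset of a space of dimension $np+l-J$. The projection of the slice therefore has finite $\cH^{l-(J-np)}$ measure. Finitely many neighborhoods $\mathcal O$ cover $K$, and the lemma follows.
\end{proof}

\section{Generic segregated states}\label{s:6}

\subsection{Proof of Theorem \ref{t:ae}}
If all blow-ups at a point $x\in R(U^t)$ are cylinders, they belong to $\cC_k$ for a single $k\geq4$. Hence $e_{\cC_k}(U^t,x,r)\to0$ as $r\to0$. Since $\ind\cC_k\geq n+1$, Lemma \ref{l:main} with $p=1$ proves ii. Assertion i.\ follows from ii.\ and Theorem \ref{t:cyl} when $n\geq3$. When $n=2$ it follows from ii.\ alone, because every cone is then a cylinder.

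For iii., let $\mathcal X$ be the set of normalized cones of any degree with index greater than $n$, with the distance $\|d(C,C')\|_1$. Denote by $\cK_C$ the orbit of $C$. Since $\mathcal X$ is separable, it is covered by countably many of the balls
\[
\{C':\|d(C,C')\|_1<\eta(\cK_C)\},\qquad C\in\mathcal X .
\]
If all blow-ups at $x$ are rotations of a cone $C'$ in one of these balls, then $\limsup_{r\to0}e_{\cK_C}(U^t,x,r)<\eta(\cK_C)$. By Lemma \ref{l:main}, this happens only for $t$ in a set of codimension at least one. For all other $t$, a blow-up which is unique up to rotations has index at most $n$. Proposition \ref{p:exp}.i and Lemma \ref{l:clean} then give $m_{U^t}(x)\leq n+1$.

Finally, let $n=2$. At a point where $k$ arcs meet, all blow-ups lie in $\cC_k$, and $\ind\cC_k-2=k-3$. The last assertion is Lemma \ref{l:main} with $\cK_i=\cC_{k_i}$. \qed

\subsection{Proof of Theorem \ref{t:main}}
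For $n\geq3$, a compact set $K\subset\Omega$, and rational numbers $s>n-3$ and $\eps>0$, define
\[
\mathcal G:=\{U\in\cU_N(\Omega)\setminus\{0\}:\cH^s_\infty(R(U)\cap K)<\eps\}.
\]
For $n=2$, replace the condition by $R(U)\cap K=\emptyset$. As $K$ runs over an exhaustion of $\Omega$, the intersection of these countably many sets is the set of maps satisfying \eqref{e:main}. We show that each $\mathcal G$ is open and dense.

\medskip
\noindent\textbf{Openness.}
Let $U_j\to U\in\mathcal G$ in $H^1$. By (F2) and (F5), every limit of points of $R(U_j)\cap K$ belongs to $R(U)\cap K$. So any open cover of $R(U)\cap K$ also covers $R(U_j)\cap K$ for large $j$. Hence $U_j\in\mathcal G$ for large $j$.

\medskip
\noindent\textbf{Density.}
Suppose that $W_j\in H^1(\Omega;\Sigma_N)$ converge in $H^1$ to $U\in\cU_N(\Omega)$. Then the minimizers with the traces of $W_j$ also converge to $U$ in $H^1$. Indeed, the upper limit of their energies is at most the energy of $U$. By uniqueness their weak limit is $U$, and convergence of the energies makes the convergence strong.

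Given $U\in\cU_N(\Omega)$, truncate its components at a large height to obtain a bounded map $W$ close to $U$. Fix $x_*\in\pa\Omega$. Points have zero capacity, so there are Lipschitz functions $\chi_j,\chi_j'$ with values in $[0,1]$, tending to zero in $H^1$, such that $\chi_j'=1$ near $x_*$ and $\chi_j=1$ on the support of $\chi_j'$. The maps
\[
(1-\chi_j)W+\chi'_je_1
\]
take values in $\Sigma_N$, have admissible traces, and converge to $W$ in $H^1$. Therefore the minimizers with admissible trace are dense in $\cU_N(\Omega)$.

For an admissible trace, Theorem \ref{t:ae} provides $t_j\to0$ in $Q$ with $U^{t_j}\in\mathcal G$. We may take $0\leq\kappa\leq1$ in Section \ref{s:5}. The maps $U^0+\kappa\Psi(t_j)e_1$ then take values in $\Sigma_N$, have the traces of $U^{t_j}$, and converge to $U^0$ in $H^1$. Hence $U^{t_j}\to U^0$, and $\mathcal G$ is dense.

\medskip
\noindent\textbf{Optimality.}
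Let $n\geq3$ and $N\geq4$, and assume $0\in\Omega$. We use the tetrahedral cone, whose stability also follows from the finer analysis in \cite{dss2}. Let $a_1,\dots,a_4$ be the vertices of a small regular tetrahedron $\triangle\subset\R^3$ centered at $0$, and put
\[
\omega_i:=\{x\in\R^3:x\cdot a_i>x\cdot a_j\text{ for all } j\neq i\}.
\]
Let $T_i$ be the positive homogeneous harmonic function in $\omega_i$ which vanishes on $\pa\omega_i$. We give the four functions the same normalization and extend them by zero.

By reflection, $T_i-T_j$ is harmonic across the common face of $\omega_i$ and $\omega_j$. The edges have zero capacity, so $T:=(T_1,\dots,T_4,0,\dots,0)$ is a solution in $\R^3$. We extend it trivially to $\R^3\times\R^{n-3}$. Choose a closed ball $B'\subset\R^{n-3}$ with $\triangle\times B'\subset\Omega$.

The face $F_i$ of $\triangle$ opposite to $a_i$ is disjoint from $\ov\omega_i$. By Lemma \ref{l:clean}, every $V$ in a neighborhood of $T$ in $\cU_N(\Omega)$ has the following two properties: $v_i\equiv0$ near $F_i\times B'$ for $i\leq4$, and $v_i\equiv0$ near $\triangle\times B'$ for $i>4$. For each $y\in B'$, the closed sets
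\[
A_i:=\{x\in\triangle:(x,y)\in\ov{\{v_i>0\}}\},\qquad i=1,\dots,4,
\]
thus cover $\triangle$, and $A_i\cap F_i=\emptyset$. By the Knaster--Kuratowski--Mazurkiewicz lemma they have a common point $x$. Then $m_V(x,y)\geq4$, so $(x,y)\in R(V)$. The projection of $R(V)$ on $\R^{n-3}$ therefore contains $B'$, and $\cH^{n-3}(R(V))>0$. \qed

\end{document}
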